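\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm,geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\vr}{\varrho}\newcommand{\vt}{\vartheta}\newcommand{\eps}{\varepsilon}
\newcommand{\vu}{\bm u}\newcommand{\vv}{\bm v}\newcommand{\vw}{\bm w}\newcommand{\vn}{\bm n}
\newcommand{\vV}{\bm V}\newcommand{\vG}{\bm G}\newcommand{\vF}{\bm F}
\newcommand{\Div}{\operatorname{div}}\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}\newcommand{\bB}{\mathbb B}\newcommand{\bH}{\mathbb H}
\newcommand{\bM}{\mathbb M}\newcommand{\bQ}{\mathbb Q}\newcommand{\I}{\mathbb I}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,{\rm d}}\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
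\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{Blow-up with bounded density and temperature for the compressible Navier--Stokes--Fourier system\\ with density-dependent viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nash conjectured that a viscous heat-conducting flow stays regular as long as its density and temperature stay under control. This is a theorem for a gas with constant transport coefficients. We show that it is false for strong solutions when the viscosity depends on the density. For a perfect gas in the plane with viscosity coefficients $\mu\vr^\alpha$ and $\lambda\vr^\alpha$, where $\mu>0$ and $-\mu<\lambda<2(\alpha-1)\mu$, we construct an unforced strong solution that blows up in finite time. Up to the singular time its density and temperature remain arbitrarily close to constants, and its velocity remains bounded and H\"older continuous. The initial density lies in a Sobolev space $W^{1,q}$ with $q>2$, and the data are smooth except at one point.
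\end{abstract}

\section{Introduction}

A computation of a compressible viscous flow is usually trusted as long as the density and the temperature stay in a physically reasonable range. Behind this practice stands a conjecture of Nash \cite{Nash58}: a flow should remain regular unless a gross singularity, such as an infinite density or temperature, appears.

For the perfect gas with constant transport coefficients the conjecture is true. Sun, Wang and Zhang \cite{SWZ} and Wen and Zhu \cite{WZ} proved it under restrictions on the viscosity coefficients, which were removed by Feireisl, Wen and Zhu \cite{FWZ}. Criteria that also involve the velocity are due to Huang and Li \cite{HL} and, for general equations of state, to Abbatiello et al.\ \cite{ABC}. Basari\'c et al.\ \cite{BLMSY} used this conditional regularity to derive error estimates for a finite volume method with bounded numerical density and temperature; see also \cite{FLSY}. The general fluid of Nash \cite{Nash62}, however, has transport coefficients that depend on the state. The known implosions do not test the conjecture for such fluids, since their density becomes infinite. This holds for constant viscosity \cite{MRRS}, for density-dependent viscosity \cite{CLZ}, and with heat conduction \cite{GH}.

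In this paper we show that \emph{the conjecture fails for strong solutions if the viscosity depends on the density}. We consider the system
\begin{subequations}\label{NSF}
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p&=\Div\bS,\\
c_v\big(\partial_t(\vr\vt)+\Div(\vr\vt\vu)\big)-\kappa\Delta\vt&=\bS:\nabla\vu-p\Div\vu
\end{align}
\end{subequations}
in $(0,T)\times\R^2$ for the density $\vr$, the velocity $\vu$ and the temperature $\vt$, with far-field state $(1,0,1)$. The constants $c_v,\kappa$ are positive, and
\begin{equation}\label{law}
p=\vr\vt,\qquad \bS=\vr^\alpha\big(\mu(\nabla\vu+\nabla^T\vu)+\lambda\Div\vu\,\I\big).
\end{equation}
The case $\alpha=0$ is the model of \cite{BLMSY,FWZ}. We assume instead
\begin{equation}\label{hyp}
\mu>0,\qquad \mu+\lambda>0,\qquad 2\alpha\mu>2\mu+\lambda .
\end{equation}
An example is a gas with constant kinematic viscosity, $\alpha=1$, and $\lambda=-\frac23\mu$. Theorem \ref{main} provides a strong solution with
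\[
|\vr-1|+|\vt-1|\ \text{ as small as we please},\qquad \vu\ \text{ bounded},\qquad \int_0^T\norm{\nabla\vu}_{L^\infty}\dd t=\infty .
\]
To our knowledge this is the first singularity for a compressible viscous fluid at which the state stays in a compact subset of the physical region. The initial density is only in $W^{1,q}$ near one point, with $q>2$ close to $2$. We do not decide whether the same can happen for $C^\infty$ data.

The mechanism is as follows. Near a hyperbolic stagnation point a density wave directed along the stretching axis grows, because the less viscous fluid is stretched faster. A suitable packet of such waves leaves the density at the stagnation point almost unchanged, but increases the strain felt by all smaller scales. We place one packet at each scale $8^{-j}$. Each matures faster than the previous one, and infinitely many mature in finite time. One scalar parameter has to be tuned to prevent a slow drift of the density.

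The linear instability is known in geophysics from the formation of melt bands; see Stevenson \cite{Stev} and Spiegelman \cite{Spi}. Using a small H\"older exponent to reduce a nonlocal equation to a scale-by-scale model is an idea of Elgindi \cite{Elg}. Chains of layers in which the outer ones amplify the inner ones were used by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Both of these works concern the incompressible Euler equations.

Section \ref{S2} collects the facts on strong solutions that we need. Section \ref{S3} introduces a multiscale approximation, whose stability and consistency are studied in Section \ref{S4}. The main result is stated and proved in Section \ref{S5}. The appendices contain the proofs of the auxiliary estimates.

\section{Strong solution}\label{S2}

We write $E^q=L^2\cap L^q(\R^2)$ and work in the usual class of strong solutions with density in $W^{1,q}$, cf.\ \cite{CK,WZ}.

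\begin{Definition}
Let $q>2$. A solution of \eqref{NSF} is a strong solution of class $q$ on $[0,T)$ if, for every $T'<T$, the functions $\vr,\vt$ are bounded above and away from zero on $[0,T']\times\R^2$ and
\[
\vr-1,\ \nabla\vr,\ \partial_t\vr,\ \vu,\ \nabla^2\vu,\ \partial_t\vu\in L^\infty(0,T';E^q),\qquad
\vt-1,\ \nabla^2\vt,\ \partial_t\vt\in L^4(0,T';E^q).
\]
\end{Definition}

We call a solution \emph{smooth} if $(\vr-1,\vu,\vt-1)$ is continuous in time with values in every $H^n(\R^2)$. Smooth data with $\vr_0,\vt_0>0$ generate a unique local smooth solution, which depends continuously on the data; see Kawashima \cite{Kaw}.

After rescaling $t$ and $x$ by the same factor we may assume $\mu=1$. Put
\[
b=1+\lambda>0,\qquad \bar b=\frac b{1+b},\qquad k=\frac{2\alpha}{1+b}>1,\qquad \psi=\alpha\log\vr,
\]
and let a dot denote the material derivative $\partial_t+\vu\cdot\nabla$. Then $\bS=e^\psi\bS_0(\nabla\vu)$, where $\bS_0(\nabla\vu)=\nabla\vu+\nabla^T\vu+\lambda\Div\vu\,\I$ and $\Div\bS_0(\nabla\vu)=\cL\vu:=\Delta\vu+b\nabla\Div\vu$. The first two equations become
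\begin{equation}\label{ref}
\dot\psi=-\alpha\Div\vu,\qquad \cL\vu=-\bB\nabla\psi+\vF,
\end{equation}
with
\[
\bB=\bS_0(\nabla\vu)-P\I,\qquad P=\vr^{1-\alpha}\vt/\alpha,\qquad \vF=\vr^{1-\alpha}(\dot\vu+\nabla\vt).
\]
The next lemma, proved in Appendix \ref{AppA}, shows that $\vF$ stays bounded however rough the density becomes.

\begin{Lemma}[Uniform bounds]\label{rough}
Let $2<q<4$, $b(q-2)^2\le2$ and $C_0>0$. There are $\sigma_0,T_0,C>0$ with the following property. Consider a smooth solution on $[0,t_0)$, $t_0\le T_0$, with $\vt_0=1$,
\[
\norm{(\psi_0,\vu_0,\dot\vu(0))}_{E^q}\le C_0\qquad\text{and}\qquad |\psi|\le\sigma_0 .
\]
Then, for $t<t_0$,
\begin{align*}
&\norm{\vu}_{W^{1,2}\cap W^{1,8}}+\norm{\dot\vu}_{E^q}\le C,\qquad
\norm{\vu-\vu_0}_{L^2}\le Ct,\qquad \norm{\psi}_{L^2}\le C(\norm{\psi_0}_{L^2}+t),\\
&\norm{(\vt-1,\nabla\vt)}_{E^q}+\norm{(\partial_t\vt,\nabla^2\vt)}_{L^4(0,t;E^q)}\le Ct^{1/4}.
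\end{align*}
If in addition $|\nabla\vu|\le K$, then
\begin{equation}\label{prop}
\norm{\nabla\psi}_{L^m}+\norm{\nabla^2\vu}_{L^m}\le C(K)\big(1+\norm{\nabla\psi_0}_{L^m}\big)\qquad\text{for }2\le m\le q,
\end{equation}
and the solution extends smoothly beyond $t_0$.
\end{Lemma}

\section{The multiscale approximation}\label{S3}

All solutions below are symmetric under the two coordinate reflections. That is, $\vr$ and $\vt$ are even in $x_1$ and $x_2$, while $u_l$ is odd in $x_l$ and even in the other variable. By uniqueness this symmetry is inherited from the data.

\subsection{Notations}

Let $\bH={\rm diag}(-1,1)$ and $\bQ=\nabla\Delta^{-1}\Div$. For $q>2$ put $\beta=1-2/q$.

\begin{Lemma}[Weighted estimates]\label{weight}
Let $\omega=1$, or $\omega=\min(1,|x|/\ell)^{2\beta}$ with any $\ell>0$. If $q>2$ is close enough to $2$, then
\[
\norm{\omega\bQ\vG}_{L^q}\le C\norm{\omega\vG}_{L^q},\qquad \norm{\omega\nabla^2\vv}_{L^q}\le C\norm{\omega\cL\vv}_{L^q},
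\]
with $C$ independent of $\ell$. Moreover, every gradient field $\vG$ satisfies
\begin{equation}\label{sharp}
\int\omega^q|\vG|^{q-2}\vG\cdot(k\bQ\bH\vG-\bH\vG)\dd x\le\tfrac98(k-1)\norm{\omega\vG}_{L^q}^q .
\end{equation}
\end{Lemma}
The proof is in Appendix \ref{AppB}.

\paragraph{Parameters.} Fix $q$ as in Lemmas \ref{rough} and \ref{weight}, with $\beta\le\min(1,k-1)/100$, and set
\[
\nu=\frac\beta{10},\qquad c_0=\frac34(k-1),\qquad \Lambda=\frac{\bar b}{k(k+2)}>0.
\]
We then choose, in this order,
\begin{itemize}
\item a small $\sigma\le\sigma_0$, the admissible size of $\psi$;
\item a small $\delta=1/(k+4n)$, $n\in\mathbb N$;
\item a large integer $j_0$, and we put $\eps=2^{-4\nu j_0/3}$.
\end{itemize}
The number of scales $N>j_0$ and the parameter $\zeta\in[-\zeta_0,\zeta_0]$, $\zeta_0=\bar b\sigma/4$, remain free. The constants in $\lesssim$ and $O(\cdot)$ do not depend on $\delta,j_0,N,\zeta$, on time, or on the scale indices. Constants $C_\delta$ may depend on $\delta$. By $o(1)$ we denote a quantity that tends to zero as $\delta\to0$, with the same uniformity, provided $j_0\ge j_0(\delta)$.

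\paragraph{Scales and phases.} Let $\varphi$ be a radial Schwartz function with $\hat\varphi=1$ on $\{|\xi|\le1\}$ and $\hat\varphi=0$ on $\{|\xi|\ge2\}$. Given scales $\ell_0(t),\dots,\ell_N(t)$, the average of a function $H$ at scale $j$ is
\[
H_j(t)=\int\varphi(y)H(t,\ell_j(t)y)\dd y .
\]
By symmetry the averages of $\nabla\vu$ and $\bB$ have the form
\[
\bM_j:=(\nabla\vu)_j=s_j\bH+\tfrac12d_j\I,\qquad \bB_j=2s_j\bH+\pi_j\I,\qquad \pi_j=bd_j-P_j .
\]
For $j<j_0$ we take $\ell_j=8^{-j}$. For $j_0\le j\le N$ the scale $\ell_j$ and the \emph{phase} $\tau_j$ solve
\begin{equation}\label{ode}
\begin{aligned}
\ddt\ell_j&=(s_j+\tfrac12d_j)\ell_j,& \ell_j(0)&=8^{-j},\\
\ddt\tau_j&=s_j,& \tau_j(0)&=-\sqrt\delta-\eps\delta\Lambda e^\zeta(j-j_0).
\end{aligned}
\end{equation}
For these $j$ we also put
\[
y_j=\tau_j/\delta,\qquad A_j(t)=\exp\Big(-\bar b\big(\psi_j(t)-\psi_j(0)\big)-\frac k2\int_0^tP_j\dd t'\Big).
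\]
The perturbation at scale $j$ will be measured against
\[
w_j=2^{-\nu j}\quad(j<j_0),\qquad w_j=2^{-\nu j_0}e^{c_0\tau_j}=\eps^{3/4}e^{c_0\tau_j}\quad(j\ge j_0).
\]

\paragraph{Norms.} Suppose that
\begin{equation}\label{B1}
7\le\ell_j/\ell_{j+1}\le9,\qquad 2^{-2\nu}\le w_{j+1}/w_j\le2^{2\nu}\qquad(0\le j<N).
\end{equation}
Divide the plane into $\Omega_0=\{|x|>\ell_1\}$, the annuli $\Omega_m=\{\ell_{m+1}<|x|\le\ell_m\}$, $0<m<N$, and $\Omega_N=\{|x|\le\ell_N\}$. With $\omega_j=\ell_j^\beta\min(1,|x|/\ell_j)^{2\beta}$ for $j<N$ and $\omega_N=\ell_N^\beta$, define
\[
\norm H_j=\norm{\omega_jH}_{L^q},\qquad [H]_m=\ell_m^\beta\norm H_{L^q(\Omega_m)} .
\]
Comparing the weights on each $\Omega_m$ we get
\begin{equation}\label{ann}
[H]_j\lesssim\norm H_j\lesssim\sum_m2^{-\beta|j-m|}[H]_m .
\end{equation}
We shall also use the Morrey inequalities
\begin{equation}\label{mor}
\begin{gathered}
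\norm{H-H_m}_{L^\infty(\Omega_m)}\lesssim\norm{\nabla H}_m\quad(m\ge1),\qquad |H_{m+1}-H_m|\lesssim\norm{\nabla H}_m\quad(m<N),\\
\norm H_{L^\infty(\Omega_0)}+|H_0|\lesssim\norm H_{L^2}+\norm{\nabla H}_0 .
\end{gathered}
\end{equation}
The first two follow from H\"older's inequality. Indeed, $H(x)-H_m$ and $H_{m+1}-H_m$ are integrals of $\nabla H(y)$ against kernels bounded by $C|x-y|^{-1}(1+|y|/\ell_m)^{-3}$ and $C\ell_m^{-1}(1+|y|/\ell_m)^{-3}$, respectively.

\subsection{Layers and initial data}

Let $K(\tau,z)=e^{k\tau}(1+z^2e^{4\tau})^{-k/2}$.

\begin{Lemma}[Profile]\label{profile}
There is an even $h\in C_c^\infty(-\frac1{10},\frac1{10})$ such that $f(\tau)=\int K(\tau,z)h(z)\dd z$ satisfies
\[
\big|\partial_\tau^i\big(f(\tau)-\delta^2(e^{\tau/\delta}-e^{k\tau})\big)\big|\le\delta^3e^{k\tau}\qquad\text{for }\tau\le1,\ i=0,1,2.
\]
\end{Lemma}
\begin{proof}
The coefficient of $z^{2n}$ in the Taylor series of $K$ is $\binom{-k/2}ne^{\tau/\delta}\ne0$, and $K(\tau,0)=e^{k\tau}$. Hence a linear combination of the Dirac mass at $0$ and its derivative of order $2n$ gives exactly $\delta^2(e^{\tau/\delta}-e^{k\tau})$. Mollify this distribution. The convergence is uniform in $\tau$ because $e^{-k\tau}\partial_\tau^iK$ is a smooth function of $(e^{4\tau},z)\in[0,e^4]\times\R$.
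\end{proof}

Fix an even $\chi\in C_c^\infty(\{2<|\xi|<3\})$ with $\int_\R\chi=1$.

\begin{Definition}[Layers]
For $j_0\le j\le N$ put
\[
a_j(t,x)=\eps A_j\iint K(\tau_j,z)\exp\Big(i\xi\,\frac{ze^{2\tau_j}x_1+x_2}{\ell_j}\Big)h(z)\chi(\xi)\dd z\dd\xi ,
\]
and let $\vv_j$ be the decaying solution of $\cL\vv_j=-\bB_j\nabla a_j$.
\end{Definition}

The function $a_j$ is real and even in each variable. If $\tau_j\le1$, then $a_j$ and $\vv_j$ are Schwartz functions whose spectrum lies in the annulus with radii $2/\ell_j$ and $4/\ell_j$. Under \eqref{B1} this gives
\begin{equation}\label{band}
(a_i)_j=a_i(t,0),\quad(\nabla\vv_i)_j=\nabla\vv_i(t,0)\quad\text{for }i<j,\qquad (a_i)_j=0,\quad(\nabla\vv_i)_j=0\quad\text{for }i\ge j.
\end{equation}

\begin{Lemma}[Properties of the layers]\label{layer}
Assume \eqref{B1}, $\tau_j\le1$ and $|\log A_j|\le1$. Then
\begin{equation}\label{aeq}
\partial_ta_j+\bM_jx\cdot\nabla a_j+\alpha\Div\vv_j=\gamma_ja_j,\qquad \gamma_j:=-\bar b\Big(\ddt\psi_j+\alpha d_j\Big).
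\end{equation}
At the origin, with $f$ and its derivatives evaluated at $\tau_j$,
\begin{equation}\label{centre}
a_j(t,0)=\eps A_jf,\qquad
\nabla\vv_j(t,0)=\eps\Lambda A_js_jf''\,\bH+O\big(\eps(|s_j|+|\pi_j|)(|f|+|f'|)\big).
\end{equation}
Finally, for $l=1,2$,
\begin{equation}\label{abound}
[\nabla a_j]_m+[x_l\partial_l\nabla a_j]_m\le C_\delta\,\eps^{1/4}\,2^{-\beta|j-m|}w_j .
\end{equation}
\end{Lemma}
\begin{proof}
Consider one of the plane waves that form $a_j$. Denote its value by $a$ and its direction by $\vn$, and let
\[
\Gamma=\vn\cdot\bH\vn=\frac{1-z^2e^{4\tau_j}}{1+z^2e^{4\tau_j}} .
\]
This wave contributes $-a\big(\bB_j\vn-\bar b(\vn\cdot\bB_j\vn)\vn\big)\otimes\vn$ to $\nabla\vv_j$. Its contributions to $\Div\vv_j$ and to $\frac12\bH:\nabla\vv_j$ are therefore
\[
-a\,\frac{2s_j\Gamma+\pi_j}{1+b}\qquad\text{and}\qquad -a\Big(s_j(1-\bar b\,\Gamma^2)+\frac{\pi_j\Gamma}{2(1+b)}\Big).
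\]
Direct differentiation gives
\[
\partial_\tau K=k\Gamma K,\qquad \partial_\tau^2K=\big(k(k+2)\Gamma^2-2k\big)K .
\]
The matrix $\nabla\vv_j(t,0)$ is diagonal by symmetry, so integration in $z$ and $\xi$ yields \eqref{centre}. By \eqref{ode} the exponential factor is transported by $\bM_jx$. The logarithmic time derivative of $A_jK$ equals $ks_j\Gamma+\frac k2\pi_j+\gamma_j$. This proves \eqref{aeq}.

Next, $a_j=\eps A_je^{k\tau_j}\Psi(e^{2\tau_j}x_1/\ell_j,x_2/\ell_j)$, where $\Psi$ ranges over a bounded subset of the Schwartz class. Hence both functions $H$ in \eqref{abound} satisfy
\[
\norm H_{L^\infty}\le C_\delta\eps e^{k\tau_j}\ell_j^{-1},\qquad
\norm{|x|^{2\beta}H}_{L^q}\le C_\delta\eps e^{(k-1-3\beta)\tau_j}\ell_j^\beta .
\]
Use the first bound for $m\ge j$, the second for $m<j$, and $k-1-3\beta\ge c_0$.
\end{proof}

Summing \eqref{abound} with the help of \eqref{B1} and \eqref{ann} we obtain
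\begin{equation}\label{asum}
\Big\lVert\sum_i\nabla a_i\Big\rVert_j\le C_\delta\eps^{1/4}w_j=o(1)\,w_j .
\end{equation}

\paragraph{Initial data.} Fix a symmetric $\bar\vu\in C_c^\infty(\R^2)$ that equals $\bH x$ near the origin. The layers at $t=0$ are explicit. We set
\begin{equation}\label{data}
\psi_0=\sum_{j=j_0}^Na_j(0),\qquad \vt_0=1,\qquad
\vu_0-\Div\big(e^{\psi_0}\bS_0(\nabla\vu_0)\big)+\nabla\vr_0=\bar\vu-\cL\bar\vu ,
\end{equation}
where $\vr_0=e^{\psi_0/\alpha}$ and the last equation is solved by the Lax--Milgram lemma. These data are smooth, symmetric, and continuous in $\zeta$.

We have $\norm{\psi_0}_{L^2}\le C_\delta\eps$. By \eqref{band}, \eqref{centre} and Lemma \ref{profile}, all averages of $\psi_0$ are bounded by $C\eps\delta^2\sum_je^{k\tau_j(0)}\lesssim\delta$. Thus \eqref{mor} and \eqref{asum} give $\norm{\psi_0}_{L^2\cap L^\infty}=o(1)$. The elliptic estimate \eqref{meyers}, applied to $\vu_0-\bar\vu$, gives $\norm{\vu_0-\bar\vu}_{W^{1,2}\cap W^{1,8}}=o(1)$. Since $\vr_0\dot\vu(0)=\vu_0-\bar\vu+\cL\bar\vu$, Lemma \ref{rough} applies with a constant $C_0$ determined by $\bar\vu$.

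\section{Stability and consistency of the approximation}\label{S4}

Consider the smooth solution with the data \eqref{data}. Let $t_*=t_*(N,\zeta)$ be the supremum of the times $t\le3\sqrt\delta$ such that the solution exists on $[0,t]$ and satisfies there
\[
\norm\psi_{L^\infty}<\sigma,\qquad y_N<-1 .
\]
For $t<t_*$ the bounds of Lemma \ref{rough} hold. We take $\sigma$ and $\delta$ so small that $|\bar b\psi_j+\zeta|\le\frac12$ and $|\log A_j|\le1$. Note that $A_j=e^{-\bar b\psi_j+o(1)}$.

Let $\eta_0>0$ be a small constant, to be fixed in the next two proofs independently of $\delta$ and $j_0$. In Lemmas \ref{static}--\ref{rec} we assume that \eqref{B1} and
\begin{gather}
\norm{\nabla\psi}_j\le\eta_0w_j\quad(0\le j\le N),\qquad y_j\le2\quad(j_0\le j\le N),\label{B2}\\
s_j\ge\tfrac12,\qquad |d_j|\le\eta_0s_j\quad(j_0\le j\le N)\label{B3}
\end{gather}
hold up to the time considered. Condition \eqref{B3} is used only to integrate in time, so it is not needed for the conclusions at $t=0$. Put
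\[
S_j=\max_m2^{-\nu|j-m|}\big(1+\norm{\nabla\vu}_{L^\infty(\Omega_m)}\big),\qquad\text{so that}\qquad S_m\le2^{\nu|j-m|}S_j .
\]

\begin{Lemma}[Bounds on the velocity gradient]\label{static}
We have $S_j\approx1+|\bM_j|$ for all $j$, and $S_j\lesssim1$ for $j\le j_0$. Moreover $\norm{\nabla^2\vu}_j\lesssim S_jw_j$, and
\begin{equation}\label{osc}
\mathcal O_j:=|\nabla\vu-\bM_j|+|\bB-\bB_j|+\sum_{l=1}^2\Big|\frac{u_l}{x_l}-(\bM_j)_{ll}\Big|\lesssim S_jw_j2^{3\nu|j-m|}\quad\text{in }\Omega_m .
\end{equation}
For $j\ge j_0$ we have $|\gamma_j|\lesssim S_jw_j$.
\end{Lemma}
\begin{proof}
By \eqref{B1}, $\ell_j^\beta\le2^{-\beta j}\le w_j^2$. Hence Lemma \ref{rough} gives
\begin{equation}\label{force}
\norm\vF_j+\norm{\nabla\vt}_j\lesssim w_j^2 .
\end{equation}
From \eqref{ref}, Lemma \ref{weight} and \eqref{ann},
\[
\norm{\nabla^2\vu}_j\lesssim\sum_m2^{-\beta|j-m|}S_m\eta_0w_m+w_j^2\lesssim(\eta_0S_j+1)w_j .
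\]
Summing \eqref{mor}, and using $w_0=1$ when $m=0$, we find
\[
\norm{\nabla\vu-\bM_j}_{L^\infty(\Omega_m)}\lesssim\sum_{i\text{ between }j\text{ and }m}(\eta_0S_i+1)w_i ,
\]
where the endpoints are included in the sum.

Since $w_i\le1$, the sum is at most $C(\eta_0S_j+1)2^{\nu|j-m|}$. Thus $|\bM_j|\lesssim S_j\lesssim1+|\bM_j|+\eta_0S_j$, and the last term is absorbed if $\eta_0$ is small. The sum is also at most $CS_jw_j2^{3\nu|j-m|}$, which bounds the first term in \eqref{osc}. The second term is treated in the same way, as $P$ is bounded and $\norm{\nabla P}_j\lesssim w_j$.

By symmetry, $u_l/x_l$ is the mean over $\theta\in(0,1)$ of $\partial_lu_l$ at the point obtained from $x$ by multiplying $x_l$ by $\theta$. If $x\in\Omega_m$, this point lies in some $\Omega_{m'}$ with $m\le m'\le m+1+\log_2(1/\theta)$. As $\theta^{-3\nu}$ is integrable, \eqref{osc} follows.

Next, $|\bM_0|\lesssim1$, $|\bM_{j+1}-\bM_j|\lesssim(1+|\bM_j|)w_j$ and $\sum_{j<j_0}w_j\lesssim1$. Hence $S_j\lesssim1$ for $j\le j_0$. Finally,
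\[
\ddt\psi_j+\alpha d_j=\Big(\big((s_j+\tfrac12d_j)x-\vu\big)\cdot\nabla\psi\Big)_j .
\]
The right-hand side is $O(S_jw_j)$ by \eqref{osc}, \eqref{B2} and H\"older's inequality on each $\Omega_m$.
\end{proof}

We now compare the solution with the sum of the layers. Let
\[
r=\psi-\sum_ia_i,\qquad \vV=\vu-\sum_i\vv_i .
\]

\begin{Lemma}[Error estimate]\label{err}
For $0\le j\le N$,
\[
\norm{\nabla r}_j\lesssim w_j^2,\qquad \norm{\nabla^2\vV}_j\lesssim S_jw_j^2,\qquad \norm{\nabla\psi}_j=o(1)\,w_j .
\]
\end{Lemma}
\begin{proof}
\textbf{Step 1: consistency.} By \eqref{ref} and \eqref{aeq},
\begin{align*}
\cL\vV&=-\bB\nabla r-\sum_i(\bB-\bB_i)\nabla a_i+\vF,\\
\dot r&=-\alpha\Div\vV-\sum_i\big((\vu-\bM_ix)\cdot\nabla a_i+\gamma_ia_i\big).
\end{align*}
Let
\[
\mathcal R_i=|\bB-\bB_i|\,|\nabla a_i|+\big|\nabla\big((\vu-\bM_ix)\cdot\nabla a_i\big)\big|+|\gamma_i|\,|\nabla a_i| .
\]
Then $\mathcal R_i\lesssim(\mathcal O_i+|\gamma_i|)\big(|\nabla a_i|+\sum_l|x_l\partial_l\nabla a_i|\big)$. Lemma \ref{static} and \eqref{abound} give
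\[
[\mathcal R_i]_m\lesssim S_iw_i^2\,2^{(3\nu-\beta)|i-m|}\le S_mw_m^2\,2^{(8\nu-\beta)|i-m|}.
\]
Put $\vG=\nabla r$. By \eqref{B2} and \eqref{asum}, $[\vG]_m\lesssim w_m$. Since $8\nu<\beta$, we conclude from \eqref{ann} and \eqref{osc} that
\begin{equation}\label{res}
\Big\lVert\sum_i\mathcal R_i\Big\rVert_j+\norm{\mathcal O_j\vG}_j\lesssim S_jw_j^2 .
\end{equation}
Now fix $j$ and freeze the coefficients at scale $j$. We use $(1+b)\nabla\Div\vV=\bQ\cL\vV$ and $\bQ\vG=\vG$. Together with \eqref{force} and \eqref{res} this gives
\begin{equation}\label{frozen}
\cL\vV=-\bB_j\vG+\bm E_1,\qquad
\dot\vG=s_j(k\bQ\bH\vG-\bH\vG)+\tfrac12(k\pi_j-d_j)\vG+\bm E_2,
\end{equation}
where $\norm{\bm E_1}_j+\norm{\bm E_2}_j\lesssim S_jw_j^2$.

\textbf{Step 2: stability.} Multiply the second equation in \eqref{frozen} by $\omega_j^q|\vG|^{q-2}\vG$ and integrate. By \eqref{ode} and the definition of $\mathcal O_j$,
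\[
|(\partial_t+\vu\cdot\nabla)\log\omega_j|\le3\beta(|s_j|+|d_j|)+C\mathcal O_j,\qquad |\Div\vu|\le|d_j|+C\mathcal O_j .
\]
The terms containing $\mathcal O_j$ are controlled by \eqref{res}. Recall that $\vG(0)=0$.

For $j<j_0$ we get $\ddt\norm\vG_j\lesssim\norm\vG_j+w_j^2$, so $\norm\vG_j\lesssim\sqrt\delta\,w_j^2$. For $j\ge j_0$ we use \eqref{sharp} and \eqref{B3}. If $\eta_0$ is small, they give
\[
\ddt\norm\vG_j\le\Big(\tfrac54(k-1)s_j+C\Big)\norm\vG_j+Cs_jw_j^2 .
\]
Here $s_j\dd t={\rm d}\tau_j$ and $w_j^2=\eps^{3/2}e^{\frac32(k-1)\tau_j}$. As $\frac32>\frac54$, Gronwall's lemma yields
\[
\norm\vG_j\lesssim\eps^{3/2}\int_{-\infty}^{\tau_j}e^{\frac54(k-1)(\tau_j-\tau)}e^{\frac32(k-1)\tau}\dd\tau\lesssim w_j^2 .
\]
The bound on $\vV$ follows from \eqref{frozen} and Lemma \ref{weight}. The bound on $\nabla\psi$ follows from \eqref{asum}.
\end{proof}

The error is quadratic in $w_j$, so the averages obey a closed recursion up to small remainders. For $j\ge j_0$ let
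\[
Y_j=y_j-\bar b\psi_j-\zeta,\qquad \cE_j=\eps\big(\delta e^{y_j}+\delta^2e^{c_0\tau_j}\big).
\]

\begin{Lemma}[Recursion between scales]\label{rec}
For $j_0\le j<N$,
\begin{subequations}
\begin{align}
\psi_{j+1}-\psi_j&=\eps\delta^2A_j\big(e^{y_j}-e^{k\tau_j}+O(\delta e^{c_0\tau_j})\big),\label{R1}\\
s_{j+1}-s_j&=\eps\Lambda A_je^{y_j}s_j+O(S_j\cE_j),\qquad d_{j+1}-d_j=O(S_j\cE_j),\label{R2}\\
Y_{j+1}-Y_j&=\eps\Lambda e^\zeta\big(e^{Y_j}-1+o(1)\big).\label{R3}
\end{align}
\end{subequations}
\end{Lemma}
\begin{proof}
By \eqref{band}, \eqref{mor} and Lemma \ref{err},
\[
\psi_{j+1}-\psi_j=a_j(t,0)+O(w_j^2),\qquad \bM_{j+1}-\bM_j=\nabla\vv_j(t,0)+O(S_jw_j^2).
\]
For large $j_0$ we have $w_j^2\le\eps\delta^3e^{c_0\tau_j}$. Hence \eqref{centre} and Lemma \ref{profile} give \eqref{R1} and \eqref{R2}.

Now integrate the first relation in \eqref{R2} in time. By \eqref{B3}, $S_j\lesssim s_j$, and therefore $\int_0^tS_j\cE_j\dd t'\lesssim\eps\delta^2$. Since $|\ddt A_j|\lesssim s_j$, an integration by parts gives
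\[
\int_0^tA_je^{y_j}s_j\dd t'=\delta A_je^{y_j}+O(\delta^2).
\]
Taking the initial phases \eqref{ode} into account, we arrive at
\[
y_{j+1}-y_j=\eps\Lambda\big(A_je^{y_j}-e^\zeta+O(\delta)\big).
\]
This is \eqref{R3}, because $A_j=e^{-\bar b\psi_j+o(1)}$ and $\psi_{j+1}-\psi_j=O(\eps\delta^2)$.
\end{proof}

Choose $\eta=\eta(\delta)\ge\sqrt\delta$, with $\eta\to0$ as $\delta\to0$, such that the $o(1)$ term in \eqref{R3} is at most $\eta/4$ in modulus. Let $J=J(t)$ be the first index $j\ge j_0$ with $Y_j\le-\eta$. It exists because $Y_N\le-\frac12$. The layers with $j<J$ are the mature ones.

\begin{Proposition}\label{boot}
The solution is smooth on $[0,t_*]$, and \eqref{B1}, \eqref{B2}, \eqref{B3} hold there. Moreover:
\begin{itemize}
\item[(i)] $|Y_j|\le\eta$ for $j_0\le j<J$, and $Y_j$ decreases in $j$ for $j\ge J$;
\item[(ii)] $\sum_{j\ge J}\eps e^{y_j}\lesssim1/\eta$, $\ \sum_{j\ge J}\cE_j=o(1)$, and $\psi_j-\psi_J=o(1)$ for $j\ge J$;
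\item[(iii)] $\psi_{j_0}=o(1)$ and $\norm\psi_{L^\infty}\le\max_{j\ge j_0}|\psi_j|+o(1)$;
\item[(iv)] at $t=t_*$ either $\norm\psi_{L^\infty}=\sigma$ or $y_N=-1$.
\end{itemize}
\end{Proposition}
\begin{proof}
Assume \eqref{B1}, \eqref{B2} on $[0,t]$ and, if $t>0$, also \eqref{B3}. We prove (i)--(iii) and show that all these conditions hold strictly at time $t$. Since \eqref{B1} and \eqref{B2} hold initially by \eqref{ode} and \eqref{asum}, they then hold on $[0,t_*)$ together with \eqref{B3}, by continuity.

\textbf{Step 1: phases.} If $Y_j\ge\eta$ for some $j$, then by \eqref{R3} the sequence increases from that index on. This contradicts $Y_N\le-\frac12$. For $j\ge J$, \eqref{R3} gives $Y_{j+1}\le Y_j-c\eps\eta$ with a fixed $c>0$. This proves (i) and $y_j\le1$. Summing geometric series we get
\[
\sum_{j\ge J}\eps e^{y_j}\lesssim\frac1\eta,\qquad \sum_{j\ge J}\eps\delta^2e^{c_0\tau_j}\lesssim\frac\delta\eta\le\sqrt\delta .
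\]
With \eqref{R1} this proves (ii).

\textbf{Step 2: scales and density.} For $j\ge j_0$, the quantities $\log(\ell_j/\ell_{j+1})$ and $\tau_{j+1}-\tau_j$ differ from their initial values by at most $C\int_0^tS_jw_j\dd t'\lesssim w_j=o(1)$. Also $\log(8^{j_0}\ell_{j_0})$ and $\tau_{j_0}$ are $O(\sqrt\delta)$. Hence \eqref{B1} holds strictly. So does \eqref{B2}, by Lemma \ref{err} and Step 1. Statement (iii) follows from \eqref{mor}, using $\norm{\nabla\psi}_j=o(1)w_j$, $\sum_{j\le j_0}w_j\lesssim1$ and $\norm\psi_{L^2}=o(1)$.

\textbf{Step 3: strain.} For each fixed $i<j_0$, Lemma \ref{static} gives $|\bM_{j_0}-\bM_i|\lesssim2^{-\nu i}$. Since $\norm{\vu-\bar\vu}_{L^2}=o(1)$, the matrix $\bM_i$ tends to $(\nabla\bar\vu)_i$ as $\delta\to0$. In turn $(\nabla\bar\vu)_i\to\bH$ as $i\to\infty$. Thus $s_{j_0}=1+o(1)$ and $d_{j_0}=o(1)$.

We continue by induction. Suppose \eqref{B3} holds at time $t$ for the indices $i\le j$, so that $S_i\lesssim s_i$. For $i<J$ we have $\cE_i\lesssim\delta\eps e^{y_i}$, and \eqref{R2} gives
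\[
s_{i+1}\ge s_i,\qquad |d_{i+1}-d_i|\lesssim\delta(s_{i+1}-s_i).
\]
For $i\ge J$ it gives $s_{i+1}\ge(1-C\cE_i)s_i$ and $|d_{i+1}-d_i|\lesssim\cE_is_i$. By (ii) we obtain $s_{j+1}\ge(1-o(1))\max_{i\le j}s_i$ and $d_{j+1}=o(1)s_{j+1}$. Hence \eqref{B3} holds strictly.

\textbf{Step 4.} On $[0,t_*)$ we have $|\nabla\vu|\le2^{\nu N}S_0\lesssim2^{\nu N}$. By Lemma \ref{rough} the solution extends beyond $t_*$. Finally, $-\sqrt\delta+t/2\le\tau_{j_0}\le\delta$ shows that $t_*<3\sqrt\delta$, which proves (iv).
\end{proof}

\section{Blow-up}\label{S5}

We can now state and prove the main result.

\begin{Theorem}[Main result: Blow-up with bounded density and temperature]\label{main}
Assume \eqref{law} and \eqref{hyp}. For every $\sigma_*>0$ there exist $q_*>2$, $T\in(0,\sigma_*)$ and a strong solution of \eqref{NSF} of class $q_*$ on $[0,T)$ with the following properties. The initial temperature equals $1$, and $\vr_0,\vu_0$ are smooth in $\R^2\setminus\{0\}$. The solution satisfies
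\[
|\vr-1|+|\vt-1|\le\sigma_*\quad\text{in }[0,T)\times\R^2,\qquad \sup_{t<T}\norm{\vu(t)}_{L^2\cap C^{3/4}}<\infty,
\]
and yet
\begin{equation}\label{blow}
\int_0^T\norm{\nabla\vu}_{L^\infty}\dd t=\infty,\qquad \limsup_{t\to T}\norm{\nabla\vr(t)}_{L^{q_*}}=\infty .
\end{equation}
\end{Theorem}

\begin{Remark}\hspace{1pt}
\begin{itemize}
\item The solution is a limit of smooth solutions. Hence, even for smooth flows, the bounds on $\vr,\vt,\vu$ and the $W^{1,q_*}\times W^{2,q_*}$ norm of $(\vr_0-1,\vu_0)$ do not control $\nabla\vu$ in $L^1(0,T;L^\infty)$. For these fluids, boundedness of the state cannot replace the existence of a strong solution in this class as a hypothesis for error estimates.
\item The proof also applies to the barotropic system with any smooth pressure law. One omits the temperature and takes $P=\vr^{1-\alpha}p'(\vr)/\alpha$.
\item Equality in the last condition of \eqref{hyp} is the relation of Bresch and Desjardins \cite{BD}, under which barotropic flows obey an $L^2$ estimate for the density gradient. Our construction needs the $L^2$ norm of $\nabla a_j$ to grow, which happens at the rate $(k-1)s_j$. We make no claim for $k\le1$.
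\item Extended independently of $x_3$, the solution also solves the three-dimensional system. Under Stokes' hypothesis $\lambda=-\frac23\mu$ this covers every $\alpha>\frac23$. The initial density is then H\"older continuous, but we do not obtain $\nabla\vr_0\in L^q$ with $q>3$.
\end{itemize}
\end{Remark}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: choice of $\zeta$.} Fix $N$. We show that for some $\zeta$ the first alternative in Proposition \ref{boot}(iv) does not occur.

For $j_0\le j<J$ we have $y_j=\bar b\psi_j+\zeta+o(1)$. By \eqref{R1}, the increment $\psi_{j+1}-\psi_j$ then has the sign of $\bar b\psi_j+\zeta$ whenever $|\bar b\psi_j+\zeta|\ge\bar b\sigma/12$. Together with Proposition \ref{boot}(ii) this shows that, at any fixed time and for any $j\ge j_0$,
\begin{equation}\label{mono}
\pm(\bar b\psi_j+\zeta)\ge\bar b\sigma/12\quad\Longrightarrow\quad\pm(\psi_i-\psi_j)\ge-o(1)\quad\text{for all }i\ge j.
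\end{equation}
Recall that $|\zeta|\le\bar b\sigma/4$. So at a fixed time the sequence $(\psi_j)_{j\ge j_0}$ cannot take both a value above $\sigma/3$ and a value below $-\sigma/3$.

Let $Z_\pm$ be the set of $\zeta\in[-\zeta_0,\zeta_0]$ such that $\pm\psi_j(t)>\sigma/2$ for some $j\ge j_0$ and $t<t_*$. Both sets are relatively open, by continuous dependence on the data.

They are also disjoint. Indeed, suppose $\psi_j(t)>\sigma/2$. By Proposition \ref{boot}(ii),(iii) and \eqref{R1}, there is $i$ with $j_0\le i<J(t)$ and $\psi_i(t)\ge\sigma/2-o(1)$. Then $y_i(t)\ge-1$, while $y_i\le1$ at all later times. As $|\ddt\psi_i|\lesssim s_i=\delta\ddt y_i$, the value $\psi_i$ changes only by $O(\delta)$ after time $t$, and so stays above $\sigma/3$. Hence no $\psi_m$ can fall below $-\sigma/2$ at time $t$ or later. The same argument applies with the signs reversed.

Finally, \eqref{mono} with $j=j_0$ shows that $\zeta_0\notin Z_-$ and $-\zeta_0\notin Z_+$. Since the interval is connected, some $\zeta_N$ belongs to neither set. For this value $\norm\psi_{L^\infty}\le\sigma/2+o(1)$ on $[0,t_*]$, and therefore $y_N(t_*)=-1$. We denote the corresponding solution by $(\vr^N,\vu^N,\vt^N)$.

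\textbf{Step 2: bounds independent of $N$.} From now on $\delta$ and $j_0$ are fixed. By Proposition \ref{boot}(i), at $t=t_*$ we have $Y_j\ge\min(-\eta,Y_N)\ge-\frac32$, and so $y_j\ge-2$, for all $j\ge j_0$. Let $t_j^N\le t_*$ be the first time at which $y_j=-2$. By \eqref{ode},
\begin{equation}\label{low}
\int_0^{t_j^N}s_j\dd t\ge\eps\delta\Lambda e^{-\zeta_0}(j-j_0).
\end{equation}
For $t\le t_j^N$ we have $J(t)\le j$. Then \eqref{R2} and Proposition \ref{boot}(ii) give, for all $m\ge j_0$,
\[
\log\frac{s_m}{s_{j_0}}\lesssim\sum_i(\eps e^{y_i}+\cE_i)\lesssim\eps j+\frac1\eta .
\]
By Lemma \ref{static} it follows that
\begin{equation}\label{up}
\norm{\nabla\vu^N(t)}_{L^\infty}\le C(j)\qquad\text{for }t\le t_j^N,
\end{equation}
with $C(j)$ independent of $N$.

The formula for $a_j$ in the proof of Lemma \ref{layer} shows that, for $m\ge2$,
\[
\norm{\nabla a_j(0)}_{L^m}\le C_\delta\,8^{(1-2/m)j}e^{(k-1)\tau_j(0)} .
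\]
The phases $\tau_j(0)$ decrease linearly in $j$, uniformly in $\zeta$. Hence there is $q_*\in(2,q]$ such that these norms are summable for $m=2$ and $m=q_*$, uniformly in $\zeta$. Thus $\nabla\psi_0^N$ is bounded in $E^{q_*}$. By \eqref{up} and Lemma \ref{rough}, the solutions are bounded in the norms of class $q_*$ on $[0,t_j^N]$, uniformly in $N$.

\textbf{Step 3: the limit $N\to\infty$.} Pass to a subsequence along which $\zeta_N$ converges and $t_j^N\to t_j$ for every $j$. Let $T=\sup_jt_j\le3\sqrt\delta$. We have $T>0$ because $s_{j_0}\lesssim1$.

By Step 2 and the Arzel\`a--Ascoli theorem, along a further subsequence $\vr^N,\vu^N,\nabla\vu^N,\vt^N$ converge locally uniformly in $[0,T)\times\R^2$. The higher derivatives converge weakly. The limit is a strong solution of class $q_*$. It satisfies $|\psi|\le\sigma$, $\vt=1+o(1)$ and $\norm\vu_{W^{1,2}\cap W^{1,8}}\lesssim1$ on $[0,T)$. This gives the asserted bounds if $\sigma$ and $\delta$ are small.

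Its initial value is $\psi_0=\sum_{j\ge j_0}a_j(0)$. The $j$-th term decays rapidly, with all derivatives, outside a ball of radius $C4^{-j}$. So $\vr_0$ is smooth away from the origin, and by the elliptic equation in \eqref{data} so is $\vu_0$.

Fix $j$. The scale $\ell_j$ stays in $[9^{-j},7^{-j}]$, so $s_j$ is bounded uniformly in $N$ and $t$. For each $t<T$ we have $\nabla\vu^N(t)\rightharpoonup\nabla\vu(t)$ in $L^2$, whence
\[
\limsup_{N\to\infty}s_j(t)\le C\norm{\nabla\vu(t)}_{L^\infty}
\]
with $C$ depending only on $\varphi$. Fatou's lemma and \eqref{low} give
\[
C\int_0^T\norm{\nabla\vu}_{L^\infty}\dd t\ge\eps\delta\Lambda e^{-\zeta_0}(j-j_0).
\]
Letting $j\to\infty$ proves the first part of \eqref{blow}.

Finally, by \eqref{ref},
\[
\norm{\nabla^2\vu}_{L^{q_*}}\le C(1+\norm{\nabla\vu}_{L^\infty})\norm{\nabla\psi}_{L^{q_*}}+C .
\]
Moreover $\norm{\nabla\vu}_{L^\infty}\le C\norm{\nabla^2\vu}_{L^{q_*}}^\theta$ for some $\theta<1$, because $\nabla\vu$ is bounded in $L^2$. A bound on $\nabla\psi$ in $L^\infty(0,T;L^{q_*})$ would therefore bound $\nabla\vu$. This proves the second part.
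\end{proof}

\appendix

\section{Proof of the uniform bounds}\label{AppA}

We prove Lemma \ref{rough} by a continuity argument. Write $E=E^q$ and $\Theta=\vt-1$. Assume that on $[0,t]$
\begin{equation}\label{Aboot}
\norm{(\psi,\vu,\dot\vu)}_E\le C_1:=10(C_0+1),\qquad \norm\Theta_{L^2\cap L^\infty}\le\tfrac12 .
\end{equation}
The constants below may depend on $C_1$.

\paragraph{Step 1: velocity gradient.} Let $2\le m\le8$. The operator $({\rm Id}-\cL)^{-1}$ maps $L^2$ and $\Div L^m$ into $W^{1,m}$. Hence, if $\sigma_0$ is small,
\begin{equation}\label{meyers}
\vv-\Div\big(e^\psi\bS_0(\nabla\vv)\big)=\bm g+\Div\mathbb G\quad\Longrightarrow\quad
\norm\vv_{W^{1,m}}\lesssim\norm{\bm g}_{L^2}+\norm{\mathbb G}_{L^m}.
\end{equation}
Taking $\vv=\vu$, $\bm g=\vu-\vr\dot\vu$ and $\mathbb G=(1-p)\I$, we bound $\vu$ in $W^{1,2}\cap W^{1,8}$. In particular $\vu$ is bounded, and $|\nabla\vu|+|\nabla\vu|^2$ is bounded in $E$.

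\paragraph{Step 2: temperature.} We have $\Theta(0)=0$ and
\[
c_v\partial_t\Theta-\kappa\Delta\Theta=c_v(1-\vr)\partial_t\Theta-c_v\vr\vu\cdot\nabla\Theta+\bS:\nabla\vu-p\Div\vu .
\]
Apply maximal regularity for the heat equation in $L^4(0,t;E)$, together with the trace embedding into $L^\infty(0,t;W^{1,2}\cap W^{1,q})$. The first two terms on the right are absorbed if $\sigma_0$ and $T_0$ are small. The others have norm at most $Ct^{1/4}$. This gives the stated bounds on $\vt$. It also gives $\norm\Theta_{L^\infty}+\norm{\dot\vt}_{L^4(0,t;E)}\le Ct^{1/4}$.

\paragraph{Step 3: material derivative.} Following Hoff \cite{Hoff}, apply $\partial_t+\Div(\,\cdot\,\vu)$ to each component of the momentum equation. Since $\dot\psi=-\alpha\Div\vu$ and $\dot p=-p\Div\vu+\vr\dot\vt$, the field $\vw=\dot\vu$ satisfies
\[
\vr\dot\vw=\cL\vw+\Div\big((e^\psi-1)\bS_0(\nabla\vw)+\mathbb G\big),\qquad |\mathbb G|\lesssim|\nabla\vu|^2+|\nabla\vu|+|\dot\vt| .
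\]
For $m\in\{2,q\}$ we have
\[
-\int\cL\vw\cdot|\vw|^{m-2}\vw\dd x\ge\Big(1-\frac b4(m-2)^2\Big)\int|\vw|^{m-2}|\nabla\vw|^2\dd x .
\]
Testing with $|\vw|^{m-2}\vw$ therefore gives $\ddt\norm{\vr^{1/m}\vw}_{L^m}^2\lesssim\norm{\mathbb G}_{L^m}^2$ if $\sigma_0$ is small. The right-hand side has time integral at most $Ct^{1/2}$. Further,
\[
\ddt\norm{\vr^{1/m}\vu}_{L^m}\lesssim\norm{\dot\vu}_{L^m},\qquad \ddt\norm{\vr^{1/m}\psi}_{L^m}\lesssim\norm{\Div\vu}_{L^m}.
\]
For small $T_0$ these estimates improve \eqref{Aboot}. They also give the bound on $\norm\psi_{L^2}$. The bound on $\vu-\vu_0$ follows from $\partial_t\vu=\dot\vu-\vu\cdot\nabla\vu$.

\paragraph{Step 4: continuation.} Let $|\nabla\vu|\le K$. From \eqref{ref},
\[
\ddt\norm{\nabla\psi}_{L^m}\le C(K)\norm{\nabla\psi}_{L^m}+C\norm{\nabla^2\vu}_{L^m},\qquad
\norm{\nabla^2\vu}_{L^m}\le C(K)\norm{\nabla\psi}_{L^m}+C\norm\vF_{L^m}.
\]
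Gronwall's lemma gives \eqref{prop}. In particular $\vr$ is uniformly H\"older continuous.

Now $\partial_t\vu-\vr^{\alpha-1}\cL\vu$ and $\partial_t\vt-\frac\kappa{c_v\vr}\Delta\vt$ are bounded pointwise by $C(K)(|\nabla\vu|+|\nabla\psi|+|\nabla\vt|)$. Parabolic systems with uniformly continuous coefficients obey the $W^{2,1}_m$ estimate \cite{Sol}. Combined with the differential inequality above, it bounds $\nabla\psi$ in $L^\infty(0,t_0;L^m)$ and $(\vu,\Theta)$ in $W^{2,1}_m$, for all $2\le m<\infty$.

We then differentiate the equations in $x$ repeatedly. At each stage the highest derivatives enter linearly with bounded coefficients. The other terms are products of quantities already bounded in every $L^m$. The same argument thus bounds all Sobolev norms on $[0,t_0)$, and local existence extends the solution.\qed

\section{Proof of the weighted estimates}\label{AppB}

Let $\mathcal T$ be a Fourier multiplier whose matrix symbol is homogeneous of degree zero and smooth away from the origin. Let $\norm{\mathcal T}$ be its norm on $L^2$. Put $\varpi=\min(1,|x|/\ell)$, or $\varpi=1$. Then $\varpi^4$ is a Muckenhoupt $A_4$ weight, with a constant independent of $\ell$. Hence $\norm{\varpi\mathcal T\vG}_{L^4}\le C_{\mathcal T}\norm{\varpi\vG}_{L^4}$ by \cite[Chapter V]{Stein}.

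We have $\frac1q=\frac{1-2\beta}2+\frac{2\beta}4$ and $\omega=\varpi^{2\beta}$. Interpolation with change of measure \cite{SW} therefore gives
\begin{equation}\label{interp}
\norm{\omega\mathcal T\vG}_{L^q}\le\norm{\mathcal T}^{1-2\beta}C_{\mathcal T}^{2\beta}\norm{\omega\vG}_{L^q}.
\end{equation}
The first two assertions of Lemma \ref{weight} follow with $\mathcal T=\bQ$ and $\mathcal T=\nabla^2\cL^{-1}$.

To prove \eqref{sharp}, take $L\ge k$ and $\mathcal T=(L+k\bQ\bH-\bH)\bQ$. At a frequency with direction $\vn$, its symbol annihilates $\vn^\perp$ and maps $\vn$ to
\[
\big(L+(k-1)\,\vn\cdot\bH\vn\big)\vn-(\vn^\perp\cdot\bH\vn)\vn^\perp .
\]
Thus $\norm{\mathcal T}^2\le(L+k-1)^2+1$. Fix $L$ so large that $\norm{\mathcal T}\le L+\frac{11}{10}(k-1)$. Then take $\beta$ so small that the constant in \eqref{interp} is at most $L+\frac98(k-1)$. A gradient field satisfies $k\bQ\bH\vG-\bH\vG=\mathcal T\vG-L\vG$, and \eqref{sharp} follows from H\"older's inequality.\qed

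\end{document}
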